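\documentclass[12pt]{article}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sp}{\mathbf{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\new}{\mathrm{new}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\df}{\mathrm{def}}
\newcommand{\dist}{\mathrm{dist}}
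\newcommand{\lk}{\mathrm{lk}}

\title{Near optimal covers of hyperbolic manifolds are rigid\\ in dimension four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\footnotesize
We prove that a finite cover of a closed hyperbolic $n$-manifold, $n\geq4$, whose new Laplace eigenvalues all exceed $n-2+\varepsilon$ is isolated in the Hamming metric. The threshold $n-2$ is sharp, and it lies strictly below the optimal spectral gap $(n-1)^2/4$. It follows that in these dimensions the analogue of Friedman's theorem fails for every non-trivial model of random covers that depends stably on random permutations.

The same rigidity holds for strongly convergent permutation representations of a large class of groups, including every non-abelian right-angled Artin group whose graph has no separating clique. Whether near optimal covers exist in dimension at least four remains open.

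\tableofcontents
\end{abstract}

\section{Introduction}

Let $\Gamma$ be a group with a finite symmetric generating set $S$. A finite $\Gamma$-set $X$ gives a unitary representation $\pi_X$ on $\ell^2(X)$, and $\pi_X^0$ will be its restriction to the functions of mean zero. A sequence $\{X_i\}_{i=1}^\infty$ \emph{converges strongly} if
\[
\lim_{i\to\infty}\|\pi_{X_i}^0(z)\|=\|\lambda_\Gamma(z)\|\qquad\text{for all }z\in\C[\Gamma],
\]
where $\lambda_\Gamma$ is the regular representation. When $\Gamma$ is the fundamental group of a closed Riemannian manifold $M$, the set $X$ determines a cover $M_X\to M$. We write $\lambda_\new(X)$ for the least eigenvalue of the Laplacian on the orthogonal complement of $L^2(M)$ in $L^2(M_X)$.

The \emph{defect} of a map $u:X\to Y$ between $\Gamma$-sets is
\[
\df(u)=\#\{(s,x)\in S\times X\,:\,u(sx)\neq su(x)\}.
\]
Call a family $\cX$ of finite $\Gamma$-sets \emph{rigid} if there are $\delta,C>0$ with the following property. For every $X\in\cX$, every $\Gamma$-set $Y$ and every $u:X\to Y$ with $\df(u)\leq\delta|X|$, some equivariant map $X\to Y$ differs from $u$ at no more than $C\,\df(u)$ points.

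\begin{thm}\label{thm:main}
Let $M$ be a closed hyperbolic manifold of dimension $n\geq4$ and let $\lambda>n-2$. Then the finite $\pi_1(M)$-sets $X$ with $\lambda_\new(X)\geq\lambda$ form a rigid family.

More generally, let $M$ be a closed locally symmetric manifold with maximal sectional curvature $-1$ and volume entropy $h>2$. Then the same holds for every $\lambda>h-1$.
\end{thm}

In the real hyperbolic case $h=n-1$, and the condition $h>2$ excludes only $\HH^2$ and $\HH^3$ from the symmetric spaces of negative curvature. Covers of large degree satisfy $\lambda_\new\leq h^2/4+o(1)$, and a sequence of covers is \emph{near optimal} if $\lambda_\new\to h^2/4$. Since
\[
\frac{h^2}{4}-(h-1)=\frac{(h-2)^2}{4},
\]
Theorem \ref{thm:main} applies to near optimal covers as soon as $h>2$. In dimension three the threshold is equal to the optimal gap, and there is no obstruction.

For $\phi,\psi\in\Hom(\Gamma,S_N)$ put
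\[
d(\phi,\psi)=\frac1N\,\#\{(s,x)\in S\times\{1,\dots,N\}\,:\,\phi(s)x\neq\psi(s)x\}.
\]

\begin{cor}\label{cor:isolated}
For $M$ and $\lambda$ as in Theorem \ref{thm:main} there is $\delta>0$ such that the following holds for all $N$. If $\phi,\psi\in\Hom(\pi_1(M),S_N)$ satisfy $\lambda_\new(\phi)\geq\lambda$ and $d(\phi,\psi)\leq\delta$, then $\phi$ and $\psi$ are conjugate.
\end{cor}

The next consequence concerns random covers. A \emph{permutation model} is a rule that turns a tuple of permutations into a cover, and its \emph{step} measures the effect of one transposition; see \S\ref{subsec:models}.

\begin{cor}\label{cor:models}
Let $M$ be as in Theorem \ref{thm:main}, and let $\Phi_i$ be non-trivial permutation models for $\pi_1(M)$ whose steps tend to zero. Then every value of $\Phi_i$ has $\lambda_\new\leq h-1+o_{i\to\infty}(1)$. In particular, no choice of values of the $\Phi_i$ is near optimal.
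\end{cor}

The threshold cannot be lowered.

\begin{prop}\label{prop:sharp}
For each $n\geq4$ there is a closed hyperbolic $n$-manifold whose covers with $\lambda_\new\geq n-2$ do not form a rigid family.
\end{prop}

If the gap for the Laplacian is replaced by strong convergence, the geometry can be dispensed with. Recall that $\Gamma$ has \emph{rapid decay} if there are $C,D>0$ with $\|\lambda_\Gamma(z)\|\leq C(1+r)^D\|z\|_2$ whenever $z$ is supported on the ball of radius $r$. A unitary representation $\Pi$ is \emph{tempered} if $\|\Pi(z)\|\leq\|\lambda_\Gamma(z)\|$ for all $z\in\C[\Gamma]$. We consider the condition
\begin{equation}\label{eq:star}
H^1(\Gamma,\Pi)=0\quad\text{for every tempered }\Pi.\tag{$*$}
\end{equation}

\begin{thm}\label{thm:groups}
Suppose that $\Gamma$ is finitely generated and non-amenable, has rapid decay, and satisfies \eqref{eq:star}. Then every strongly convergent sequence of finite $\Gamma$-sets is a rigid family.
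\end{thm}

We determine exactly which right-angled Artin groups satisfy \eqref{eq:star}. A clique in a graph is \emph{separating} if deleting it leaves a disconnected graph; the empty clique is allowed.

\begin{thm}\label{thm:raag}
The right-angled Artin group $A_L$ of a non-empty finite simple graph $L$ satisfies \eqref{eq:star} if and only if $L$ is not complete and has no separating clique. In that case every strongly convergent sequence of finite $A_L$-sets is a rigid family.
\end{thm}

This covers all cycles of length at least four, and in particular $\mathbf{F}_2\times\mathbf{F}_2$.

These results should be compared with the following existence theorems.
\begin{itemize}
\item Random regular graphs are almost Ramanujan, by Friedman \cite{Fri08}. Random permutation representations of free groups converge strongly, by Bordenave and Collins \cite{BC19}.
\item Finite area hyperbolic surfaces have near optimal covers, by Hide and Magee \cite{HM23} in the non-compact case and by Louder and Magee \cite{LM25} in the closed case. Magee, Puder and van Handel \cite{MPvH25} showed that uniformly random covers of a closed surface will do.
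\item Right-angled Artin groups, and hence all virtually special groups, have strongly convergent \emph{unitary} representations, by Magee and Thomas \cite{MT23}. These can be taken with finite image, by Gao, Kunnawalkam Elayavalli, Manzoor and Patchell \cite{GKMP26}. Magee and Thomas conjectured that closed hyperbolic 3-manifolds have near optimal covers \cite[Conj.~1.5]{MT23}.
\end{itemize}
The unitary results hold in every dimension, which suggests that the passage from flat bundles to covers might also be independent of the dimension. Theorem \ref{thm:main} shows that it is not. The obstruction to strong convergence found by Magee for $\mathbf{F}_2\times\mathbf{F}_2\times\mathbf{F}_2$ \cite[Prop.~2.7]{Mag25} comes from commuting non-amenable subgroups, and so says nothing about hyperbolic groups.

We fall short of deciding the question that prompted this work.

\begin{problem}
Is there a closed hyperbolic manifold of dimension at least four with a near optimal sequence of covers?
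\end{problem}

By Theorem \ref{thm:main}, a positive answer needs covers that cannot be modified on a small set. The theorem also leaves open how common such covers are, so it does not by itself settle the case of uniformly random covers.

\subsection{Permutation models}\label{subsec:models}

A \emph{permutation model} for $\Gamma$ is any map
\[
\Phi:\Sym(I_1)\times\dots\times\Sym(I_k)\to\Hom(\Gamma,S_N),
\]
where the $I_j$ are finite sets. Its \emph{step} is the maximum of $d(\Phi(\sigma),\Phi(\sigma'))$ over all pairs in which $\sigma'$ is obtained by multiplying one coordinate of $\sigma$ by a transposition. The model is \emph{trivial} if all its values are conjugate. Here are two examples.

First, fix a homomorphism from $\Gamma$ to a free group that sends $S$ to words of length at most $\ell$, and evaluate these words on permutations of $N$ points. The step is at most $2\ell|S|/N$. Models of this kind are used in \cite{BC19,HM23,LM25}.

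Second, suppose that $\Gamma\leq A_L$ and that the elements of $S$ have length at most $\ell$ in $A_L$. Take a set of size $m$ for each non-edge of $L$ and a set of size $K$ for each vertex, and let $A_L$ act on the product of all these sets. A vertex $v$ acts by an arbitrary permutation of the product of its own set with the sets of the non-edges containing $v$. This is the permutation form of the model of \cite{MT23}; compare \cite{CdSH25}. Its step is at most $2\ell|S|/K$.

\subsection{Overview of the proof}

The graph of a map $u:X\to Y$ of small defect is an almost invariant subset of $X\times Y$. The coboundary of its indicator function, suitably normalized, converges to a cocycle with values in an ultraproduct of the spaces $\ell^2(X\times Y)$. If this cocycle is a coboundary, then $u$ can be improved, and iterating the improvement produces an equivariant map. This scheme is familiar for groups with property (T), and our use of graphs of maps follows Kun and Thom \cite{KT19}.

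The difficulty is that $Y$ is arbitrary, so the spectrum of $\ell^2(X\times Y)$ is out of our control. However, the cocycle is supported over a \emph{small} subset of $X$. For such vectors, taking norms in the $Y$ direction bounds all matrix coefficients by matrix coefficients of $\pi_X$, and the constant functions on $X$ contribute nothing in the limit. This is a form of Herz's majorization principle. We set it up in \S\ref{sec:framework} and use it to prove a criterion for rigidity in \S\ref{sec:criterion}.

For Theorem \ref{thm:main}, a gap larger than $h-1$ makes these matrix coefficients decay faster than $e^{-r}$ at distance $r$. On the other hand, a non-trivial cocycle gives an equivariant harmonic map whose derivatives have correlations of size $e^{-r}$. This last fact is essentially due to Shalom \cite{Sha00}, and we prove the version that we need. For Theorem \ref{thm:groups}, rapid decay converts the bound on absolute values of matrix coefficients into temperedness, by the argument of Cowling, Haagerup and Howe \cite{CHH88}.

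The closest geometric work is that of Fr\k{a}czyk and Lowe \cite{FL24}. They compare the decay of matrix coefficients with monotonicity formulas for minimal submanifolds, and obtain waist inequalities and stability of branched covers for certain locally symmetric spaces with property (T).

\subsection{Notation}

We write $|\gamma|$ for word length with respect to $S$. If $E$ is a finite subset of a $\Gamma$-set, then $|\partial E|=\sum_{s\in S}|sE\,\triangle\,E|$. For maps $u,u'$ with the same domain, $\dist(u,u')$ is the number of points where they differ. A \emph{cocycle} for $\Pi$ is a map $b$ with $b(\gamma\gamma')=b(\gamma)+\Pi(\gamma)b(\gamma')$, and $H^1$ is always unreduced cohomology. A \emph{weight} is a finitely supported function $c:\Gamma\to[0,\infty)$.

\section{Representation theoretic framework}\label{sec:framework}

Throughout \S\ref{sec:framework} and \S\ref{sec:criterion}, $\cX$ is a family of finite $\Gamma$-sets.

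\subsection{Small sets}

For a weight $c$ define
\[
\nu(c)=\lim_{t\to0}\ \sup\ \langle\pi_X(c)a,a'\rangle.
\]
The supremum is over $X\in\cX$ and non-negative unit vectors $a,a'\in\ell^2(X)$, each supported on at most $t|X|$ points. An empty supremum is zero. By Cauchy--Schwarz, the projection of such a vector to the constants has norm at most $\sqrt t$.

\begin{lem}\label{lem:expansion}
Suppose that $\nu(c)<\sum_\gamma c(\gamma)$ for some weight $c$. Then there are $t_0,K_0>0$ such that $|D|\leq K_0|\partial D|$ whenever $D\subset X\in\cX$ and $|D|\leq t_0|X|$.
\end{lem}

\begin{proof}
Scale $c$ to have total mass one. There are $\kappa,t_0>0$ such that $\langle\pi_X(c)1_D,1_D\rangle\leq(1-\kappa)|D|$ for all such $D$. Since $|\gamma D\,\triangle\,D|\leq|\gamma|\,|\partial D|$, we get
\[
\kappa|D|\leq\sum_\gamma c(\gamma)|\gamma D\setminus D|\leq|\partial D|\sum_\gamma c(\gamma)|\gamma|.\qedhere
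\]
\end{proof}

\subsection{Dominated representations}

\begin{defn}
A unitary representation $\Pi$ of $\Gamma$ is \emph{dominated} by $\cX$ if, for all weights $c$ and all vectors $v,w$,
\begin{equation}\label{eq:dominated}
\sum_{\gamma\in\Gamma}c(\gamma)\,|\langle\Pi(\gamma)v,w\rangle|\leq\nu(c)\,\|v\|\,\|w\|.
\end{equation}
\end{defn}

Take $X_i\in\cX$ and arbitrary $\Gamma$-sets $Y_i$. Let $\Pi_i$ be the representation on $\ell^2(X_i\times Y_i)$ given by the diagonal action. The \emph{shadow} of $f\in\ell^2(X_i\times Y_i)$ is the function
\[
|f|(x)=\|f(x,\cdot)\|_{\ell^2(Y_i)}
\]
on $X_i$; it has the same norm as $f$. Fix a free ultrafilter $\omega$ on $\N$. A bounded sequence $(f_i)$ is \emph{thin} if the proportion of $X_i$ on which $|f_i|\neq0$ tends to zero along $\omega$. The thin sequences form a $\Gamma$-invariant linear space. Let $\cH$ be the closure of its image in the Hilbert space ultraproduct of the $\ell^2(X_i\times Y_i)$, and let $\Pi$ be the representation on $\cH$.

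\begin{lem}\label{lem:thin}
The representation $\Pi$ is dominated by $\cX$.
\end{lem}

\begin{proof}
Cauchy--Schwarz in the second coordinate gives
\[
|\langle\Pi_i(\gamma)f,f'\rangle|\leq\langle\pi_{X_i}(\gamma)|f|,|f'|\rangle.
\]
Multiply by $c(\gamma)$, sum over $\gamma$, and take the limit along $\omega$. This proves \eqref{eq:dominated} for classes of thin sequences. Both sides of \eqref{eq:dominated} are continuous in $v$ and $w$, so it holds on $\cH$.
\end{proof}

\section{A criterion for rigidity}\label{sec:criterion}

\begin{thm}\label{thm:criterion}
The family $\cX$ is rigid if the following two conditions hold.
\begin{description}
\item[R1] There is a weight $c$ with $\nu(c)<\sum_\gamma c(\gamma)$.
\item[R2] $H^1(\Gamma,\Pi)=0$ for every $\Pi$ dominated by $\cX$.
\end{description}
\end{thm}

\subsection{Rounding}

We first turn an almost invariant function on $X\times Y$ into a map. Let $t_0$ and $K_0$ be as in Lemma \ref{lem:expansion}.

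\begin{lem}\label{lem:rounding}
Assume \textbf{R1}. Let $X\in\cX$, let $u:X\to Y$ have defect $m\geq1$, and let $\xi$ be the indicator function of the graph of $u$. Suppose that $9Km\leq t_0|X|$ and that $\eta\in\ell^2(X\times Y)$ is real and satisfies
\[
\|\eta-\xi\|^2\leq Km,\qquad\sum_{s\in S}\|s\eta-\eta\|^2\leq\varepsilon m.
\]
Then there is $u':X\to Y$ with $\dist(u,u')\leq9Km$ and $\df(u')\leq K'\sqrt\varepsilon\,m$, where $K'$ depends only on $K$, $K_0$ and $|S|$.
\end{lem}

\begin{proof}
Let $B=\{|\eta-\xi|\geq\frac13\}$, so that $|B|\leq9Km$. For $t\in[\frac13,\frac23]$ let $E_t=\{\eta>t\}$. This set agrees with the graph of $u$ outside $B$. If $T$ denotes truncation to the interval $[\frac13,\frac23]$, then
\[
\int_{1/3}^{2/3}|\partial E_t|\,dt=\sum_{s\in S}\ \sum_{p\in X\times Y}\big|T(\eta(s^{-1}p))-T(\eta(p))\big|.
\]
A term on the right vanishes unless $\xi(s^{-1}p)\neq\xi(p)$ or one of $p$, $s^{-1}p$ lies in $B$. The first possibility occurs for exactly $2m$ pairs $(s,p)$. So there are at most $K_1m$ non-zero terms, where $K_1=2+18K|S|$. As $T$ is 1-Lipschitz, Cauchy--Schwarz bounds the sum by $\sqrt{K_1\varepsilon}\,m$. Hence some $E=E_t$ has
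\[
|\partial E|\leq3\sqrt{K_1\varepsilon}\,m.
\]

Let $D$ be the set of $x\in X$ over which $E$ does not have exactly one point. Each such fibre meets $B$, so $|D|\leq9Km\leq t_0|X|$. If $x\in sD\,\triangle\,D$, then the fibres of $E$ and $sE$ over $x$ have different cardinalities. Therefore $|\partial D|\leq|\partial E|$, and Lemma \ref{lem:expansion} gives $|D|\leq K_0|\partial E|$.

For $x\notin D$ let $u'(x)$ be the unique point with $(x,u'(x))\in E$. On $D$ put $u'=u$. The two maps agree at every $x$ whose fibre misses $B$, so $\dist(u,u')\leq9Km$. If $x,sx\notin D$ and $u'(sx)\neq su'(x)$, then $(sx,su'(x))\in sE\setminus E$. Consequently
\[
\df(u')\leq|\partial E|+2|S||D|\leq(1+2|S|K_0)\,|\partial E|.\qedhere
\]
\end{proof}

\subsection{Halving the defect}

\begin{lem}\label{lem:halving}
Assume \textbf{R1} and \textbf{R2}. There are $\delta,C>0$ such that, for every $X\in\cX$ and $u:X\to Y$ with $\df(u)\leq\delta|X|$, some $u':X\to Y$ satisfies
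\[
\df(u')\leq\tfrac12\,\df(u),\qquad\dist(u,u')\leq C\,\df(u).
\]
\end{lem}

\begin{proof}
If not, then for each $i\in\N$ there are $X_i\in\cX$ and $u_i:X_i\to Y_i$ of defect $m_i$, with $1\leq m_i\leq|X_i|/i$, such that no map within distance $im_i$ of $u_i$ has defect at most $m_i/2$. Let $\xi_i$ be the indicator function of the graph of $u_i$, and let $(\Pi,\cH)$ be the representation of Lemma \ref{lem:thin}.

For $\gamma\in\Gamma$ there are at most $|\gamma|m_i$ points $x$ with $u_i(\gamma x)\neq\gamma u_i(x)$. So the shadow of $\Pi_i(\gamma)\xi_i-\xi_i$ is supported on at most $|\gamma|m_i$ points, and its squared norm is at most $2|\gamma|m_i$. Thus
\[
b(\gamma)=\Big(m_i^{-1/2}\big(\Pi_i(\gamma)\xi_i-\xi_i\big)\Big)_{i\in\N}
\]
is bounded and thin, and defines a cocycle with values in $\cH$. By Lemma \ref{lem:thin} and \textbf{R2}, there is $v\in\cH$ with $b(\gamma)=\Pi(\gamma)v-v$ for all $\gamma$.

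Represent $v$ by a sequence $(v_i)$ with $\|v_i\|^2\leq K$, and put $\eta_i=\xi_i-m_i^{1/2}\,\mathrm{Re}\,v_i$. Then $\|\eta_i-\xi_i\|^2\leq Km_i$, and
\[
\varepsilon_i=m_i^{-1}\sum_{s\in S}\|\Pi_i(s)\eta_i-\eta_i\|^2
\]
tends to zero along $\omega$. Choose $i$ with $i\geq9K$, $9K/i\leq t_0$ and $K'\sqrt{\varepsilon_i}\leq\frac12$. Lemma \ref{lem:rounding} now contradicts the choice of $u_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Start from $u$ with $\df(u)\leq\delta|X|$ and apply Lemma \ref{lem:halving} repeatedly. The defect is an integer that is at least halved at each stage, so we reach a map of defect zero. This map is equivariant, and its distance from $u$ is at most $C\,\df(u)(1+\frac12+\frac14+\cdots)=2C\,\df(u)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Write $M=\Gamma\backslash\Sp$, and let $G$ be the isometry group of the symmetric space $\Sp$. We use standard facts about rank one spaces, for which see \cite{Hel84}. The group $G$ is transitive on pairs of points at any given distance. Every geodesic lies in a totally geodesic plane of curvature $-1$. The area $A(r)$ of a sphere of radius $r$ is asymptotic to a positive multiple of $e^{hr}$.

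Fix $o\in\Sp$ and a Borel fundamental domain $\cF$ contained in the ball of radius $R$ about $o$. Let $c_r$ be the indicator function of $\{\gamma\in\Gamma:d(o,\gamma o)\leq r\}$. Below, $C$ and $C'$ denote positive constants that do not depend on $r$ or on the cover.

Decreasing $\lambda$ enlarges the family in Theorem \ref{thm:main}. Since $h>2$, we may therefore assume that
\[
\lambda=\sigma(h-\sigma),\qquad1<\sigma<h/2.
\]
Let $\cX$ be the family of all finite $\Gamma$-sets with $\lambda_\new\geq\lambda$.

\subsection{Decay of matrix coefficients}

\begin{lem}\label{lem:decay}
For $r\geq1$ we have $\nu(c_r)\leq Ce^{(h-\sigma)r}$.
\end{lem}

\begin{proof}
Let $X\in\cX$, so that $M_X=\Gamma\backslash(\Sp\times X)$. Let $B_\rho$ be the operator on $L^2(M_X)$ that integrates over balls of radius $\rho$ in $\Sp$. On an eigenfunction with eigenvalue $s(h-s)$ it acts by the scalar $\int_0^\rho\varphi_s(t)A(t)\,dt$, where $\varphi_s$ is the spherical function.

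The function $\varphi_s$ is an average of $s$-th powers of a positive kernel, and $\varphi_s=\varphi_{h-s}$. It follows that $|\varphi_s|\leq\varphi_\sigma$ when $\sigma\leq\mathrm{Re}\,s\leq h/2$, and this range accounts for all eigenvalues in $[\lambda,\infty)$. Also $\varphi_\sigma(t)\leq Ce^{-\sigma t}$, because $\sigma<h/2$. Hence $B_\rho$ has norm at most $Ce^{(h-\sigma)\rho}$ on the orthogonal complement of $L^2(M)$.

Let $a,a'\in\ell^2(X)$ be non-negative unit vectors, each supported on at most $t|X|$ points. Define $f\in L^2(M_X)$ by $f(z,x)=a(x)$ for $z\in\cF$, and define $f'$ from $a'$ in the same way. Both have squared norm $\vol(M)$, and their projections to $L^2(M)$ have squared norm at most $t\,\vol(M)$. Take $\rho=r+2R$. If $c_r(\gamma)=1$, then every point of $\gamma\cF$ is within $\rho$ of every point of $\cF$. By positivity,
\[
\vol(M)^2\,\langle\pi_X(c_r)a,a'\rangle\leq\langle B_\rho f,f'\rangle\leq\vol(M)\Big(t\int_0^\rho A+Ce^{(h-\sigma)\rho}\Big).
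\]
Now let $t\to0$.
\end{proof}

The translates $\gamma\cF$ with $c_r(\gamma)=1$ cover the ball of radius $r-R$ about $o$. So for large $r$,
\begin{equation}\label{eq:count}
\sum_\gamma c_r(\gamma)\geq C'e^{hr}>\nu(c_r).
\end{equation}
This proves \textbf{R1}.

\subsection{Vanishing of cohomology}

By Lemma \ref{lem:decay}, condition \textbf{R2} follows from the next proposition.

\begin{prop}\label{prop:vanishing}
Let $\sigma>1$. Suppose that a unitary representation $(\Pi,\cH)$ of $\Gamma$ satisfies
\begin{equation}\label{eq:decay}
\sum_{d(o,\gamma o)\leq r}|\langle\Pi(\gamma)v,w\rangle|\leq Ce^{(h-\sigma)r}\|v\|\|w\|
\end{equation}
for all $r\geq1$ and $v,w\in\cH$. Then $H^1(\Gamma,\Pi)=0$.
\end{prop}

\begin{proof}
Let $b$ be a cocycle. Passing to the closed span of its values, we may assume that $\cH$ is separable. We regard $\cH$ as a real Hilbert space; \eqref{eq:decay} remains true.

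\emph{Step 1. There is a smooth harmonic map $U:\Sp\to\cH$ with}
\[
U(\gamma z)=\Pi(\gamma)U(z)+b(\gamma).
\]
A partition of unity gives a smooth map $U_0$ with this equivariance. Consider the maps $f:\Sp\to\cH$ that are locally in $W^{1,2}$ and satisfy $f(\gamma z)=\Pi(\gamma)f(z)$. If $v$ is the mean of $f$ over $\cF$, then $\Pi(s)v$ is its mean over $s\cF$. The Poincar\'e inequality on a large ball therefore gives
\[
\|f-v\|_{L^2(\cF)}+\sum_{s\in S}\|\Pi(s)v-v\|\leq C\|df\|_{L^2(\cF)}.
\]
Comparing \eqref{eq:decay} with the first inequality in \eqref{eq:count} shows that $\Pi$ has no almost invariant vectors. Hence $\|f\|_{L^2(\cF)}\leq C\|df\|_{L^2(\cF)}$, and the energy $\int_\cF\|d(U_0+f)\|^2$ attains its minimum. The minimizer $U=U_0+f$ is weakly harmonic, and so it is smooth by the mean value property.

It is enough to show that $U$ is constant, for then $b$ is a coboundary.

\emph{Step 2. A lower bound for correlations.} Give $\Gamma\backslash G$ its invariant probability measure, and let $\mathcal{E}$ be the mean of $\|dU\|^2$ over $M$. Here $\|dU\|$ is the Hilbert--Schmidt norm. By transitivity on pairs, there is a function $F$ with
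\begin{equation}\label{eq:F}
F(d(z,w))=\int_{\Gamma\backslash G}\|U(gz)-U(gw)\|^2\,dg.
\end{equation}
Since $U$ is harmonic, the Laplacian $\mathrm{div}\,\nabla$ of the right side in the variable $w$ is $2\mathcal{E}$. That is, $(AF')'=2\mathcal{E}A$, and so
\begin{equation}\label{eq:Fprime}
F'(r)=\frac{2\mathcal{E}}{A(r)}\int_0^rA(t)\,dt\ \longrightarrow\ \frac{2\mathcal{E}}{h}\qquad\text{as }r\to\infty.
\end{equation}

Let $d(z,w)=r>0$ and choose a totally geodesic plane of curvature $-1$ through $z$ and $w$. In this plane, let $\xi$ and $\zeta$ be the unit vectors at $z$ and $w$ that are normal to the segment $[z,w]$ and point to a given side of it. The points $z_\alpha=\exp(\alpha\xi)$ and $w_\beta=\exp(\beta\zeta)$ satisfy
\[
\cosh d(z_\alpha,w_\beta)=\cosh\alpha\cosh\beta\cosh r-\sinh\alpha\sinh\beta.
\]
At $\alpha=\beta=0$ the first derivatives of $d(z_\alpha,w_\beta)$ vanish, and the mixed derivative is $-1/\sinh r$. Applying $\partial_\alpha\partial_\beta$ to \eqref{eq:F} therefore yields
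\[
\int_{\Gamma\backslash G}\langle dU(g\xi),dU(g\zeta)\rangle\,dg=\frac{F'(r)}{2\sinh r}.
\]
Let $Q(z,w)$ be the maximum of $|\langle dU(\xi),dU(\zeta)\rangle|$ over all unit tangent vectors $\xi$ at $z$ and $\zeta$ at $w$. This function is invariant under the diagonal action of $\Gamma$. Integrate the last identity over $w$ in a ball about $z$ and use \eqref{eq:Fprime}. For large $r$ we obtain
\begin{equation}\label{eq:lower}
\frac1{\vol(M)}\int_\cF\int_{d(z,w)\leq r}Q(z,w)\,dw\,dz\ \geq\ \int_0^r\frac{F'(t)A(t)}{2\sinh t}\,dt\ \geq\ C'\mathcal{E}e^{(h-1)r}.
\end{equation}

\emph{Step 3. An upper bound.} Let $z,w\in\cF$, and let $(e_j)$ and $(e_k')$ be orthonormal frames at $z$ and $w$. Since $dU(\gamma\zeta)=\Pi(\gamma)dU(\zeta)$, we have
\[
Q(z,\gamma w)\leq\sum_{j,k}|\langle\Pi(\gamma)dU(e_k'),dU(e_j)\rangle|.
\]
If $d(z,\gamma w)\leq r$, then $d(o,\gamma o)\leq r+2R$. Also $dU$ is bounded on $\cF$. So \eqref{eq:decay} shows that the left side of \eqref{eq:lower} is at most $Ce^{(h-\sigma)r}$. As $\sigma>1$, letting $r\to\infty$ forces $\mathcal{E}=0$.
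\end{proof}

Theorem \ref{thm:main} now follows from Theorem \ref{thm:criterion}.

\subsection{The corollaries}

\begin{proof}[Proof of Corollary \ref{cor:isolated}]
Let $X$ and $Y$ be $\{1,\dots,N\}$ with the actions $\phi$ and $\psi$. The identity map $X\to Y$ has defect $Nd(\phi,\psi)$. If $\delta$ is small enough, Theorem \ref{thm:main} gives an equivariant map $u:X\to Y$ that agrees with the identity at more than $N/2$ points. The action on $X$ is transitive because $\lambda_\new(X)>0$. So the size of $u(X)$ divides $N$. It also exceeds $N/2$, and hence $u$ is a bijection.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:models}]
Fix $\lambda>h-1$, take $\delta$ from Corollary \ref{cor:isolated}, and let $i$ be so large that $\Phi_i$ has step at most $\delta$. Suppose that $\lambda_\new(\Phi_i(\sigma))\geq\lambda$ for some $\sigma$. If $\sigma'$ differs from $\sigma$ by one transposition, then $\Phi_i(\sigma')$ is conjugate to $\Phi_i(\sigma)$. In particular it has the same value of $\lambda_\new$, and the argument can be repeated. Transpositions generate the domain of $\Phi_i$, so $\Phi_i$ is trivial, contrary to assumption.
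\end{proof}

\subsection{Sharpness}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
We use two known theorems about cocompact congruence lattices in $\mathrm{SO}(n,1)$ defined by quadratic forms. By Millson \cite{Mil76}, there is such a lattice $\Gamma$ for which $M=\Gamma\backslash\HH^n$ is an orientable manifold containing a connected, embedded, non-separating, totally geodesic hypersurface $\Sigma$. This hypersurface comes from the orthogonal complement of an integral vector $e$. By Bergeron and Clozel \cite{BC13}, when $n\geq4$ the first positive eigenvalue of every connected congruence cover of $M$ is at least $n-2$.

For a prime ideal $\mathfrak p$, let $\Gamma_{\mathfrak p}$ be the principal congruence subgroup and put $X=\Gamma/\Gamma_{\mathfrak p}$. Then $\lambda_\new(X)\geq n-2$. Let $k$ be the number of components of the preimage of $\Sigma$ in $M_X$. This is the index of the image of $\pi_1(\Sigma)$ in $\Gamma/\Gamma_{\mathfrak p}$. The group $\pi_1(\Sigma)$ preserves $\{\pm e\}$ and the orbit $\Gamma e$ is infinite, so $k\to\infty$ with the norm of $\mathfrak p$.

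The deck group permutes the $k$ components transitively, and the sum of their rational homology classes is non-zero. Hence each component is non-separating. Choose one, $\Sigma'$, and let $Y$ be the $\Gamma$-set of the connected double cover of $M_X$ that is dual to $\Sigma'$.

Represent the elements of $S$ by loops transverse to $\Sigma$, based at a point outside $\Sigma$, with $\ell$ crossings in total. By symmetry, their lifts to $M_X$ cross $\Sigma'$ exactly $\ell|X|/k$ times. The double cover is trivial over $M_X\setminus\Sigma'$, and a section there gives a map $u:X\to Y$ with $\df(u)\leq\ell|X|/k$. But $Y$ is transitive and larger than $X$, so there is no equivariant map from $X$ to $Y$.
\end{proof}

\section{Proofs of Theorems \ref{thm:groups} and \ref{thm:raag}}

\begin{proof}[Proof of Theorem \ref{thm:groups}]
Let $\cX=\{X_i\}_{i=1}^\infty$ converge strongly, and let $c$ be a weight. For $a,a'$ as in the definition of $\nu$,
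\[
\langle\pi_{X_i}(c)a,a'\rangle\leq\|\pi^0_{X_i}(c)\|+t\sum_\gamma c(\gamma).
\]
Such vectors exist only if $|X_i|\geq1/t$, so any given index $i$ is excluded once $t$ is small. Therefore $\nu(c)\leq\|\lambda_\Gamma(c)\|$. Taking $c=1_S$, Kesten's criterion gives \textbf{R1}.

Let $\Pi$ be dominated by $\cX$ and let $z\in\C[\Gamma]$ be supported on the ball of radius $r$. Apply \eqref{eq:dominated} to the weight $|z|$, and then use rapid decay. This gives
\[
\|\Pi(z)\|\leq\|\lambda_\Gamma(|z|)\|\leq C(1+r)^D\|z\|_2.
\]
The same inequality for $(z^*z)^k$ in place of $z$ gives
\[
\|\Pi(z)\|^{2k}\leq C(1+2kr)^D\|(z^*z)^k\|_2\leq C(1+2kr)^D\|\lambda_\Gamma(z)\|^{2k}.
\]
Take $2k$-th roots and let $k\to\infty$ to see that $\Pi$ is tempered. So \eqref{eq:star} implies \textbf{R2}, and Theorem \ref{thm:criterion} applies.
\end{proof}

For Theorem \ref{thm:raag} we need to know how the invariant vectors of different generators are positioned. Let $(\Pi,\cH)$ be a tempered representation of $A_L$. We write $v$ for $\Pi(v)$ when $v$ is a vertex, and $P_v$ for the orthogonal projection onto the $v$-invariant vectors.

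\begin{lem}\label{lem:projections}
If $v$ and $w$ are distinct and non-adjacent, then $P_vP_w=0$. Consequently all the $P_v$ commute.
\end{lem}

\begin{proof}
Put $a_k(v)=k^{-1}\sum_{j=1}^kv^j$. The subgroup $\langle v,w\rangle$ is free, and we first work in its regular representation. Let $p$ be the projection onto the reduced words that begin with a non-zero power of $v$. The operators $v^j(1-p)$, $j\in\mathbb Z$, have pairwise orthogonal ranges, and so do the operators $w^jp$. Hence $\|a_k(v)(1-p)\|$ and $\|p\,a_k(w)\|$ are at most $k^{-1/2}$, and
\[
\|a_k(v)a_k(w)\|\leq2k^{-1/2}.
\]
This bound passes to $\Pi$ by temperedness. By the mean ergodic theorem, $\Pi(a_k(v)a_k(w))\to P_vP_w$ in the strong operator topology, so $P_vP_w=0$. Projections of adjacent vertices commute because the vertices do.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:raag}]
If $L$ is complete, then the trivial representation is tempered and has non-zero $H^1$. If $L$ has a separating clique $\tau$, then $A_L$ is a non-trivial amalgam over the abelian group $A_\tau$. Its unbounded action on the Bass--Serre tree gives a non-zero class in $H^1(A_L,\ell^2(A_L/A_\tau))$, and this representation is tempered because $A_\tau$ is amenable. So \eqref{eq:star} fails in both cases.

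Now suppose that $L$ is not complete and has no separating clique. The link $\lk(v)$ of a vertex cannot be a clique, since it would either separate $v$ from some other vertex or make $L$ complete. So each link generates a non-amenable group, and
\[
D_v=\sum_{w\in\lk(v)}(w-1)^*(w-1)
\]
is invertible in every tempered representation $\Pi$. It also commutes with $v$.

Let $b$ be a cocycle for $\Pi$. For adjacent $v$ and $w$, the relation $vw=wv$ gives
\begin{equation}\label{eq:commute}
(w-1)b(v)=(v-1)b(w).
\end{equation}
Apply $(w-1)^*$ and sum over $w\in\lk(v)$. We find that
\[
b(v)=(v-1)\xi_v,\qquad\text{where}\quad\xi_v=D_v^{-1}\sum_{w\in\lk(v)}(w-1)^*b(w).
\]
Substituting in \eqref{eq:commute} gives $(v-1)(w-1)(\xi_v-\xi_w)=0$. Since $v$ and $w$ commute, this implies
\begin{equation}\label{eq:match}
(1-P_v)(1-P_w)(\xi_v-\xi_w)=0\qquad\text{for adjacent }v,w.
\end{equation}

For a set $\tau$ of vertices let $E_\tau=\prod_{v\in\tau}P_v\prod_{v\notin\tau}(1-P_v)$. By Lemma \ref{lem:projections}, these are orthogonal projections with sum $1$, and $E_\tau=0$ unless $\tau$ is a clique. If $\tau$ is a clique, then $L\setminus\tau$ is non-empty and connected. By \eqref{eq:match}, the vector $E_\tau\xi_v$ is then the same for all $v\notin\tau$; call it $\xi^\tau$. Let $\xi$ be the sum of the $\xi^\tau$ over all cliques. For every vertex $v$,
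\[
(1-P_v)(\xi-\xi_v)=\sum_{\tau\not\ni v}E_\tau(\xi-\xi_v)=0.
\]
Thus $b(v)=(v-1)\xi$ for all $v$, so $b$ is a coboundary. This proves \eqref{eq:star}.

Finally, $A_L$ is non-amenable, and it has rapid decay by Chatterji and Ruane \cite{CR05}. The last assertion therefore follows from Theorem \ref{thm:groups}.
\end{proof}

\end{document}
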